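\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\proof{\noindent{\bf Proof.\ \ }}
\def\endpf{\hfill$\Box$\medskip}
\newcommand{\ed}{\stackrel{d}{=}}
\newcommand{\eps}{\varepsilon}
\newcommand{\IM}{\mathbb M}
\newcommand{\IN}{\mathbb N}
\newcommand{\IR}{\mathbb R}
\newcommand{\ints}{\mathbb Z}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{The distribution of the invelope of integrated Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the law of the convex least squares fit to white noise, or equivalently of the invelope of integrated Brownian motion without drift. The vertices of the fit are generated by an explicit Markov chain, and the twice integrated residual makes independent excursions between them. As a consequence, the cone of convex sequences of length $n$ has statistical dimension $2\kappa\log n+O(1)$, where $2\kappa=0.4411\ldots$ is an explicit hypergeometric constant.
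\end{abstract}

\section{Introduction}

The concave majorant of Brownian motion describes monotone regression when the true curve is flat. With a view to convex regression, discussed at the end of this introduction, we find the distribution of its analogue of second order. Let $B$ be a Brownian motion and $Y(t)=\int_0^tB(s)ds$. The {\em invelope} of $Y$ on $(0,\infty)$ is the almost surely unique $C^2$ function $H$ such that
\begin{equation}\label{inv}
H''\ge0\mbox{ is convex},\qquad H\ge Y,\qquad H=Y\mbox{ on the support of }H'''',
\end{equation}
and $|H(t)|=O(t^{3/2}(1+|\log t|))$; see Proposition \ref{exist}. The function $H''$ is the least squares fit of a decreasing convex function to the white noise $dB$. Points in the support of the measure $H''''$ are called {\em knots}.

Our description uses the following Markov chain. Let
$$\eta_0=\beta_{5/6,1/6}\,\gamma_{7/6},\qquad \eta_1=\beta_{1/3,1/6}\,\gamma_{2/3}$$
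be products of independent beta and gamma variables with the indicated parameters. For $f,u>0$ and $x=f^3/(6u)$ put
\begin{equation}\label{psi}
\psi_0(f,u)=\sqrt{2u}\,E e^{-x-2\sqrt{x\eta_0}},\qquad
\psi_1(f,u)=\frac1{\sqrt{\pi f}}\,E e^{-x-2\sqrt{x\eta_1}},
\end{equation}
and let
$$A(l)=\begin{pmatrix}l/3&1\\ l^2/12&l/3\end{pmatrix},$$
with rows and columns indexed by $0,1$. A state $(f,u,\sigma)$ stands for a vertex at height $f$, reached by an edge of slope $-u$, with an auxiliary label $\sigma\in\{0,1\}$. The next edge has slope $-u'$ and length $l$ (measured along the time axis), and leads to the state $(f',u',\sigma')$ with $f'=f-u'l$. The density of $(u',l,\sigma')$ is
\begin{equation}\label{kernel}
\frac{A_{\sigma\sigma'}(l)}{\sqrt{2\pi l}}\,
\exp\Big(-\frac{f^3-f'^3}{6u'}\Big)\,
\frac{\psi_{\sigma'}(f',u')}{\psi_\sigma(f,u)},\qquad 0<u'<u,\quad 0<l<f/u'.
\end{equation}
Proposition \ref{eigen} shows that this has total mass one. Write $Z_i=(F_i,U_i,\sigma_i)$ for the chain and $\ell_i$ for the length of the edge leading to $Z_i$. The rule \eqref{kernel} commutes with the scalings $(F,U,\ell)\mapsto(cF,c^3U,c^{-2}\ell)$, so the {\em reduced chain} $(F_i^3/(6U_i),\sigma_i)$ is also Markov. By Lemma \ref{erg} it has a unique stationary law. Let $P^0$ govern the chain indexed by $\ints$ whose reduced chain is stationary, with the scale fixed by $T_0=1$, where $T_i=\sum_{j\le i}\ell_j$.

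\begin{theorem}\label{main}
The knots of $H$ form an increasing sequence $(t_i,i\in\ints)$ which accumulates only at $0$ and $\infty$. If they are indexed so that $t_0\le1<t_1$, then the vertices of the polygon $H''$ satisfy
\begin{equation}\label{rep}
\big(t_i,\,H''(t_i)\big)_{i\in\ints}\ \ed\ \big(T_1^{-W}T_i,\ T_1^{W/2}F_i\big)_{i\in\ints}
\end{equation}
where
\begin{itemize}
\item the law of $(T_i,F_i)_{i\in\ints}$ has density $\kappa\log T_1$ with respect to $P^0$;
\item $W$ is uniform on $(0,1)$ and independent of the chain;
\item with $\Phi(z)={}_2F_1(\frac23,\frac43;1;z)$,
\begin{equation}\label{kappa}
\kappa=\frac32-3\,\frac{\Phi'(-1)}{\Phi(-1)}=0.22057\ldots
\end{equation}
\end{itemize}
The knots have intensity $\kappa\,dt/t$, and $EH''(t)^2=\kappa/t$. Given $H$, the restrictions of $H-Y$ to the intervals $[t_{i-1},t_i]$ are independent excursions of integrated Brownian motion.
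\end{theorem}

An excursion of length $l$, defined in Section \ref{sexc}, is a positive path which starts and ends with position and velocity zero. It is distributed as $l^{3/2}{\bf e}(\cdot/l)$, where ${\bf e}$ is an excursion of length one.

Theorem \ref{main} is the counterpart of Groeneboom's theorem \cite{G83} that the faces of the Brownian concave majorant form a Poisson process, with independent Brownian excursions beneath them. Markovian descriptions of that majorant appear in \cite{PR,OP}. Balabdaoui and Pitman \cite{BP} carried Groeneboom's decomposition to $[0,1]$ by Doob's transformation, and so represented the largest gap below the majorant. Their method applies here too. Chen and Wellner \cite{CW} proved that there is almost surely a unique $C^1$ function $H_{[0,1]}\ge Y$ on $[0,1]$ which has a convex second derivative on $(0,1)$, equals $Y$ at its knots, and has the same value and derivative as $Y$ at $0$ and at $1$.

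\begin{corollary}\label{unit}
Let $Q$ be the cubic with the same value and derivative as $Y$ at $0$ and at $1$. Then $H_{[0,1]}-Q$ is distributed as $(1-x)^3H(x/(1-x))$, and its knots have intensity $\kappa\,dx/(x(1-x))$. Given $H_{[0,1]}$, the difference $H_{[0,1]}-Y$ makes independent excursions between the knots. In particular
$$\sup_{[0,1]}\,(H_{[0,1]}-Y)\ \ed\ \max_iL_i^{3/2}M_i,\qquad L_i=\frac{t_i}{1+t_i}-\frac{t_{i-1}}{1+t_{i-1}},$$
where the $M_i$ are independent copies of $\max{\bf e}$, independent of the $t_i$ in \eqref{rep}. All of this remains true conditionally on $(Y(1),B(1))$.
\end{corollary}

The proof of Theorem \ref{main} has three parts:
\begin{itemize}
\item a decomposition of $Y$ at its local minima, with explicit weights;
\item an exact formula for the law of a least squares polygon with two prescribed asymptotes, in which the matrices $A(l)$ come from a Gram determinant;
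\item the discovery that \eqref{psi} is a fixed point of the resulting transfer operator.
\end{itemize}
The first part is close to known work. Splitting a Markov process at its minimum is due to Millar \cite{Mi}, and integrated Brownian motion conditioned to be positive was studied in \cite{GJW99}. Its convex minorant under parabolic drift was studied by Sinai \cite{Si} and Bertoin \cite{Be}, and \eqref{bert} below is a form of Bertoin's theorem. We prove what we need of this. The other two parts appear to be new.

We turn to the statistical meaning of these results. The invelope was introduced, for $Y(t)+t^4$, by Groeneboom, Jongbloed and Wellner \cite{GJW01}, and it governs convex estimators at points of positive curvature. We do not treat that case. The driftless invelope governs them wherever the true curve is linear \cite{CW}. To our knowledge its law has so far been accessible only by simulation. In finite samples, let $\hat\theta$ be the projection of a standard normal vector in $\IR^n$ on the cone $\{\theta_{j-1}-2\theta_j+\theta_{j+1}\ge0\}$. The {\em statistical dimension} of this cone is $\delta_n=E|\hat\theta|^2$. It is the squared error risk of convex regression at a linear truth. Also $\delta_n-2$ is both the mean number of knots of $\hat\theta$ \cite{MW} and the null mean of the likelihood ratio statistic for linear against convex regression with known variance; compare \cite{Me}. For monotone sequences the statistical dimension is $1+\frac12+\cdots+\frac1n$; see \cite{ALMT}, and \cite{Ka} for continuous versions. For convex sequences, Guntuboyina and Sen \cite{GS} proved $\delta_n=O((\log n)^{5/4})$, and Bellec \cite{Bel} proved $\delta_n\le8\log(en)$.

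\begin{theorem}\label{dim}
With $\kappa$ as in \eqref{kappa}, $\ \delta_n=2\kappa\log n+O(1)$.
\end{theorem}

Throughout, $C$ is a finite constant which may change from line to line. We use without comment the fact \cite[Lemma 2.6]{KP} that a continuous Gaussian process with nondegenerate increments almost surely attains its minimum at no more than one point.

\section{The invelope on the half-line}

Call $H$ a {\em local invelope} on an open interval if \eqref{inv} holds there. Local invelopes forget their boundary conditions.

\begin{lemma}\label{stab}
There is an $\eps>0$ with the following property. If $r\ge4$ and $H_1,H_2$ are local invelopes on $(e^{-r},e^r)$ with $|H_i(t)|\le Kt^{3/2}$ there, then $D=H_1-H_2$ satisfies
$$\int_{1/e}^e(D^2+D'^2+D''^2)\,dt\le CK^2e^{-\eps r}.$$
\end{lemma}

\proof
By \eqref{inv}, $DD''''\le0$ as a measure. For $d(s)=e^{-3s/2}D(e^s)$ this reads $d\,(d''''-\frac52d''+\frac9{16}d)\le0$. Integration against a smooth compactly supported $\chi\ge0$ gives
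$$\int\Big(\chi d''^2+\big(\tfrac52\chi-2\chi''\big)d'^2+\big(\tfrac9{16}\chi-\tfrac54\chi''+\tfrac12\chi''''\big)d^2\Big)ds\le0 .$$
Take $\chi=1/\cosh(\eps s)$, cut off smoothly on $r-2\le|s|\le r-1$. For small $\eps$ the three coefficients are at least $\chi/2$ on $|s|\le r-2$. In the cut-off region the first term is nonnegative, the other coefficients are $O(e^{-\eps r})$, and $|d|+|d'|\le CK$ because the $H_i$ are convex.
\endpf

The covariance of $Y$ is $\Gamma(s,t)=\int_0^\infty(s-r)_+(t-r)_+dr$. The process $y(s)=e^{-3s/2}Y(e^s)$ is stationary, with covariance function
$$\gamma(s)=\tfrac12e^{-|s|/2}-\tfrac16e^{-3|s|/2}.$$
Put $y_k=\max_{[k,k+1]}|y|$. For $I=[a,b]\subset(0,\infty)$ let $\mu$ be the positive measure on $I$ which maximizes
\begin{equation}\label{obj}
\int Yd\mu-\tfrac12\iint\Gamma\,d\mu\,d\mu=\int y\,d\nu-\tfrac12\iint\gamma(s-s')\,\nu(ds)\nu(ds'),
\end{equation}
where $\nu$ is the image of $t^{3/2}\mu(dt)$ under the logarithm. Let $H_I=\int\Gamma(\cdot,s)\mu(ds)$. Then $H_I''(t)=\int(s-t)_+\mu(ds)$ is the least squares fit with knots in $I$. The conditions for a maximum say that $H_I\ge Y$ on $I$, with equality on the support of $\mu$. The maximum is $\frac12\int_0^\infty H_I''^2$.

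\begin{proposition}\label{exist}
As $I\uparrow(0,\infty)$, the functions $H_I$ converge almost surely, locally in $C^2$, to the unique invelope $H$. The law of $(Y,H)$ is invariant under $X\mapsto c^{-3/2}X(c\,\cdot)$ and under $X(t)\mapsto t^3X(1/t)$. With $\kappa_0=EH''(1)^2$,
\begin{equation}\label{growth}
E\int_0^\infty H_{I}''(t)^2dt=\kappa_0\log(b/a)+O(1).
\end{equation}
\end{proposition}

\proof
We have $\gamma*\nu=y$ on the support of $\nu$, while $\gamma>0$ everywhere and $\gamma>1/5$ on $[-1,1]$. Hence $\nu[k,k+1]\le5y_k$. Also
\begin{equation}\label{apriori}
t^{-3/2}H_I(t)+t^{1/2}H_I''(t)\le C\sum_ke^{-|k-\log t|/2}\,\nu[k,k+1].
\end{equation}
Almost surely $y_k=O(1+|k|)$. So Lemma \ref{stab}, rescaled about each point, gives both uniqueness and the convergence of $H_I,H_I',H_I''$ in $L^2_{\rm loc}$. The convergence is locally uniform by convexity, and \eqref{inv} passes to the limit. The two invariances correspond to translation and reflection of $y$. Finally, if $\log t$ lies in $\log I$ at distance $r\ge4$ from the endpoints, the lemma gives
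$$E\int_{t/e}^{et}(H_I''-H'')^2\le C(1+r)e^{-\eps r}.$$
Since $EH''(t)^2=\kappa_0/t$, this and \eqref{apriori} yield \eqref{growth}.
\endpf

\section{Excursions of integrated Brownian motion}\label{sexc}

Let $B$ now be two-sided. Let $\IM$ be the $\sigma$-finite law of $X(t)=\alpha+\beta t+Y(t)$, $t\in\IR$, when $(\alpha,\beta)$ is given Lebesgue measure. It is invariant under time shifts, time reversal and the addition of affine functions. Under $\IM$ the pair $(X,X')$ is Markov, with Lebesgue measure as its marginal law.

\begin{lemma}\label{palm}
There is a measure $\IN$ on paths which start from $X=X'=0$ and are positive up to a lifetime $\zeta$, with the following properties.
\begin{itemize}
\item[(i)] $0<\IN(\zeta>t)<\infty$ for $t>0$, and $(X,X')$ is Markov under $\IN$, with the transitions of integrated Brownian motion killed when $X$ hits $0$.
\item[(ii)] Under $\IM$, on the event that $\min_{[a,b]}X=m$ is attained at $\tau\in(a,b)$, the joint law of $\tau$, $m$ and the paths $X(\tau\mp\cdot)-m$, run up to the ends of $[a,b]$, is
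$$d\tau\ dm\ \IN(\,\cdot\,;\zeta>\tau-a)\ \IN(\,\cdot\,;\zeta>b-\tau).$$
\end{itemize}
\end{lemma}

\proof
The process $(X(t)-\min_{[0,t]}X,\,X'(t))$ is strong Markov. The point $(0,0)$ is regular for it, since $Y$ changes sign at arbitrarily small times. Take It\^o's measure of its excursions from $(0,0)$ (see \cite{Bl}), keep those whose first coordinate is initially positive, and kill them when that coordinate returns to $0$. This defines $\IN$ up to a constant factor, and gives the finiteness and the Markov property in (i).

For $j=1,2$ let $\Lambda_j\ge0$ be a bounded function of a path on $[0,r_j]$ which vanishes unless the path is positive on $(0,r_j]$. Consider the measure
$$\IM\sum_t\Lambda_1\big(X(t-\cdot)-X(t)\big)\,\Lambda_2\big(X(t+\cdot)-X(t)\big)\,\delta_{(t,X(t))}$$
on the plane. It is locally finite, because the contributing times are zeros of $X'$ separated by at least $r_1\wedge r_2$. It is translation invariant, so it equals $\Pi(\Lambda_1,\Lambda_2)\,dt\,dm$. Every contributing $t\in(0,r_1)$ starts one of the above excursions, and the first factor is predictable. The compensation formula therefore gives $\Pi(\Lambda_1,\Lambda_2)=\Pi'(\Lambda_1)\IN(\Lambda_2)$ for some $\Pi'$. By time reversal $\Pi$ is symmetric, so $\Pi'$ is a multiple of $\IN$. Interior minima occur with positive measure on intervals of every length. This gives the positivity in (i) and lets us normalize $\IN$ so that $\Pi=\IN\otimes\IN$. Then (ii) follows by a monotone class argument.
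\endpf

Let $e_t(x,v)$ be the density of $(X(t),X'(t))$ under $\IN(\,\cdot\,;\zeta>t)$. By (i) it is integrable, and it is bounded uniformly for $t$ away from $0$. For $0<s<l$, run one path forward from time $0$ under $\IN$ and another backward from time $l$, and pin both to the state $(x,v)$ at time $s$, with weight $e_s(x,v)e_{l-s}(x,-v)\,dx\,dv$. By the Markov property and time reversal the resulting measure does not depend on $s$. Its mass is
$$w(l)=\iint e_s(x,v)\,e_{l-s}(x,-v)\,dx\,dv,$$
and its normalization is the law of the {\em excursion of length $l$}. This law is reversible. It has the scaling property stated in the introduction, because (ii) shows that scaling maps $\IN$ to a multiple of itself.

We also need a drift $\phi(t)=f+ut$ in the velocity. Define $\IN^{f,u}$ by giving it, up to time $t$ and on $\{\zeta>t\}$, the Girsanov density
$$\exp\Big(\phi(t)X'(t)-uX(t)-\tfrac12\int_0^t\phi^2\Big)$$
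with respect to $\IN$. Put $S_t(f,u)=\IN^{f,u}(\zeta>t)$ and $S(f,u)=\lim_{t\to\infty}S_t(f,u)$. Let $p$ be the spectrally negative stable density with
$$\int_\IR e^{\lambda f}p(f)\,df=\exp(c_*\lambda^{3/2}),\qquad c_*=2\sqrt2/3,\quad\lambda\ge0 .$$

\begin{proposition}\label{weights}
For $q\ge0$ and $t>0$, $S_t(q,0)$ is finite. There is a constant $c_0>0$ such that for $q,l>0$ and almost all $f$,
$$S(q,0)=\sqrt q,\qquad w(l)=\frac{l^{-5/2}}{\sqrt{2\pi}},\qquad S(f,1)=c_0\,e^{f^3/6}p(f).$$
\end{proposition}

\proof
By Lemma \ref{palm} and Girsanov's theorem, the location and value of the minimum of $X(t)+qt^2/2$ on $[-T,T]$ have $\IM$-density $S_{T+t}(q,0)S_{T-t}(q,0)$ for $|t|<T$. The mass per unit of $m$ is finite. Hence $S_t(q,0)<\infty$, and the case $q=0$ gives $\int_0^1\IN(\zeta>s)ds<\infty$. For $q>0$, let $T\to\infty$ and integrate over $(\alpha,\beta)$ first. This gives
$$S(q,0)^2=E[\Theta(1)-\Theta(0)],$$
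where $\Theta$ is the right derivative of the convex minorant of $Y(t)+qt^2/2$. The process $\Theta(t)-B(t)-qt$ is stationary, so its integrable increments have mean zero. Thus $S(q,0)^2=q$.

Now let $a>0$, and suppose $u>0$, or $u=0<f$. Under $\IN^{f,u}(\,\cdot\,;\zeta=\infty)$ consider the line of slope $a$ which supports $X$ from below. It crosses level $0$ at a time $s>0$ and touches $X$ at a time $t>s$. The path lies above both $0$ and this line if and only if it lies above $0$ before $s$ and above the line after $s$. (Cutting at the crossing of two supporting lines is a device from \cite{G83}.) Use the Markov property at a time $\delta$, and apply Lemma \ref{palm}(ii) to $X(t)-at$ on $[\delta,T]$, with $m=-as$ and $s>\delta$. Letting $T\to\infty$ and $\delta\to0$, we obtain
\begin{equation}\label{renew}
S(f,u)=a\iint_{0<s<t}k_a(s,t)\,e^{a\phi(s)-\frac12\int_0^t\phi^2}\,S(\phi(t),u)\,ds\,dt,
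\end{equation}
where $k_a(s,t)=\iint e_s(x,v)e_{t-s}(x,a-v)\,dx\,dv$.

For $(f,u)=(q,0)$ this says that $a\int_0^tk_a(s,t)ds$ has Laplace transform $e^{-aq}$ at $q^2/2$. So for almost all $t$,
\begin{equation}\label{bert}
\int_0^tk_a(s,t)\,ds=(2\pi)^{-1/2}t^{-3/2}e^{-a^2/(2t)} .
\end{equation}
As $a\to0$, $k_a(s,t)\to w(t)$ by continuity of translation in $L^1$. Moreover $k_a(s,t)\le C_t\IN(\zeta>s\wedge(t-s))$. Dominated convergence gives the formula for $w$ almost everywhere, and scaling extends it to all $l$.

For $u=1$ put $\tilde S(f)=e^{-f^3/6}S(f,1)$ and $\hat S(\lambda)=\int e^{\lambda f}\tilde S(f)df$. We check that $\hat S(\lambda)<\infty$ for $\lambda>0$. For $f<-1$, the bound $S\le S_{|f|}$ gives $\tilde S(f)\le\IN(\zeta>1)$. For $q\ge1$, a path with velocity above $1$ and drift $q$ survives with probability bounded below, so
$$\IN\big(e^{qX'(1)};X'(1)>1,\zeta>1\big)\le Ce^{q^2/2}S(q,0).$$
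Hence $S(f,1)\le e^{C(1+f^2)}$ for $f\ge-1$, which suffices. Using $1\le e^{as}\le e^{at}$ and \eqref{bert} in \eqref{renew}, we get
$$e^{-a\sqrt{2\lambda}}\le\hat S(\lambda-a)/\hat S(\lambda)\le e^{-a\sqrt{2(\lambda-a)}},\qquad0<a<\lambda .$$
Therefore $(\log\hat S)'(\lambda)=\sqrt{2\lambda}$, which is the last assertion.
\endpf

\section{The least squares polygon in a wedge}

Fix $u,q>0$ and let $f^*(t)=q+u(-t)_+$. For a compactly supported positive measure $\mu$ with mass $u$ and mean zero, put
$$f(t)=q+\int(s-t)_+\mu(ds),\qquad g=f-f^* .$$
Thus $f$ is convex and agrees with the wedge $f^*$ outside a compact set. We maximize the strictly concave functional
$$J(\mu)=\int g\,dB-\tfrac12\int(f^2-f^{*2}),\qquad\mbox{where }\int g\,dB=\int Yd\mu .$$
Suppose first that $\mu$ is confined to a compact set $\mathcal K$ with points of both signs. By Lagrange duality, $\mu$ is the maximizer if and only if there is a function $H_q$ with
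\begin{equation}\label{kkt}
H_q''=f,\qquad H_q\ge Y\mbox{ on }\mathcal K,\qquad H_q=Y\mbox{ on the support of }\mu .
\end{equation}

Let $\mathcal C$ be the set of times at which $Y$ can be touched locally from above by a parabola. Scaling and the zero-one law give $\limsup_{t\downarrow0}Y(t)/t^2=\infty$. So almost surely $\mathcal C$ has measure zero and does not contain $0$. For $\mathcal K=[-T,T]$ all knots lie in $\mathcal C\cup\{\pm T\}$, and hence there are knots of both signs. Every knot satisfies $H_q'(0)t+qt^2/2\le Y(t)$. This bounds first $|H_q'(0)|$, and then all the knots, by a variable which has all moments and does not depend on $T$ or $u$. For large $T$ the maximizer therefore no longer depends on $T$, and \eqref{kkt} holds on $\IR$. Call this $f$ the {\em wedge polygon}, and let $V(u,q)$ be the maximum of $J$.

For a polygon with knots $t_0<\dots<t_n$ write $f_i=f(t_i)$ and $l_i=t_i-t_{i-1}$, so that $f_0=q-ut_0$ and $f_n=q$. Let $G$ be the Gram matrix in $L^2[t_0,t_n]$ of the piecewise linear hat functions at $t_1,\dots,t_{n-1}$, with $\det G=1$ if $n=1$. Let $G^+$ be the Gram matrix of those at $t_0,\dots,t_{n-1}$, and put $\Sigma=\det G^+/\det G$. As a Schur complement, $\Sigma\le l_1/3$. Each edge contributes $l_i/3$ to the diagonal and $l_i/6$ off it, so expansion along the first row gives, by induction,
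\begin{equation}\label{det}
\Sigma^\sigma\det G=\big(A(l_1)\cdots A(l_n)\big)_{\sigma1},\qquad\sigma=0,1 .
\end{equation}

\begin{proposition}\label{poly}
Let $u=1$. The wedge polygon has finitely many knots. On the event that there are $n+1$ of them, $(t_0,\dots,t_n,f_1,\dots,f_{n-1})$ has density
\begin{equation}\label{gibbs}
S(f_0,1)\,S(q,0)\,\det G\ \prod_{i=1}^nl_i\,w(l_i)\ \exp\Big(-\frac12\int_{t_0}^{t_n}f^2\Big)
\end{equation}
on the set where the slopes of $f$ increase strictly from $-1$ to $0$. Given $f$, the pieces of $H_q-Y$ between the knots are independent excursions.
\end{proposition}

\proof
We work on $[-T,T]$ and let $T\to\infty$ at the end. Let $\mathcal K_k\subset[-T,T]$ be finite grids which contain $\pm T$ but not $0$, with mesh tending to zero. Their maximizers $\mu_k$ converge weakly to $\mu$, by compactness and uniqueness. Let $N_k$ and $N$ be the numbers of knots.

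\smallskip\noindent{\em Step 1: $N_k\to N$ in $L^1$.}
On a grid, $g$ is the projection of a Gaussian vector on a polytope, and it lies in the relative interior of a face of dimension $N_k-2$. Gaussian integration by parts, as in \cite{MW}, gives $EN_k-2=E\int Yd\mu_k$. This tends to $E\int Yd\mu$. Since $N\le\liminf N_k$, we have $EN<\infty$, and it suffices to prove
\begin{equation}\label{stein}
E\int g\,dB\le EN-2 .
\end{equation}
Let $(h_j)$ be an orthonormal basis of $L^2[-T,T]$ consisting of bounded functions. Fix $j$, and let $g_s$ be the solution when $dB$ is replaced by $dB+sh_jdt$. This does not change $\mathcal C$. By optimality,
$$\|g_s-g_{s'}\|^2\le(s-s')\langle h_j,g_s-g_{s'}\rangle .$$
So $s\mapsto g_s$ is Lipschitz, and for almost all $s$ it has a derivative $\dot g$, with $\|\dot g\|^2\le\langle h_j,\dot g\rangle$. For a given number of atoms, their positions and masses parametrize $g$ by a $C^1$ immersion into $L^2(\IR)$. Hence, along each set of $s$ on which $N$ is constant and finite, the knots are differentiable wherever $g_s$ is. They take values in the null set $\mathcal C\cup\{\pm T\}$, so by the area formula their derivatives vanish almost everywhere.

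Thus $\dot g$ is a polygon with the same knots as $f$, vanishing outside $[t_0,t_n]$. Let $\mathcal P$ be the orthogonal projection on this space of polygons, which has dimension $N-2$. Then $\|\dot g\|\le\|\mathcal Ph_j\|$, and so $\langle h_j,\dot g\rangle\le\|\mathcal Ph_j\|^2$. Integration by parts in the variable $\int h_jdB$ gives
$$E\Big[\langle h_j,g\rangle\int h_jdB\Big]\le E\|\mathcal Ph_j\|^2 .$$
Sum over $j$. The corresponding series for $Y$ converges in mean in the uniform norm, so we obtain \eqref{stein}. It follows that the knots and heights of the grid polygons converge in probability to those of $f$.

\smallskip\noindent{\em Step 2: the law on a grid.}
Fix disjoint compact windows $I_0<\dots<I_n$ in $(-T,T)$, with $n\ge1$. Let $\varphi$ be a bounded continuous function of the $t_i$, the $f_i$, and the values of $X=H_q-Y$ at finitely many times between the windows. Assume that $\varphi$ vanishes unless the $t_i$ and $f_i$ lie in a compact set of admissible configurations with each $t_i$ interior to $I_i$.

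For fixed knots, $H_q$ is an affine function of $f_1,\dots,f_{n-1}$ and of the two constants of integration $\alpha,\beta$. The jump at $t_i$ in the slope of the chords of $H_q$ is the integral of $f$ against the hat function at $t_i$. So the map from these $n+1$ parameters to $(H_q(t_i))_{0\le i\le n}$ has Jacobian $\det G\prod l_i$. In \eqref{kkt}, we change variables from the values $Y(t_i)$ to these parameters. After integration over $\alpha,\beta$, the law of $H_q-Y$ is $\IM$ with drift $f$. Its density with respect to $\IM$ is
$$\exp\Big(\int_{-T}^Tf\,dX'-\tfrac12\int_{-T}^Tf^2\Big)=R\,\exp\Big(\int Xd\mu-\tfrac12\int_{-T}^Tf^2\Big),$$
where $R=\exp\,[f^*X'-f^{*\prime}X]_{-T}^T$. The term $\int Xd\mu$ vanishes when all $X(t_i)=0$. So on the grid $\mathcal K_k$, the expectation $E[\varphi;N_k=n+1]$ equals
\begin{equation}\label{grid}
\int df_1\cdots df_{n-1}\sum_{t_i\in I_i\cap\mathcal K_k}\IM\Big[\tilde\varphi\,R\prod_i\delta(X(t_i));\ X\ge0\mbox{ on }\mathcal K_k\Big].
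\end{equation}
Here $\tilde\varphi=\varphi\det G\prod l_i\,\exp(-\frac12\int_{-T}^Tf^2)$, and the $\delta$'s denote evaluation of a density at zero. The sum in \eqref{grid} is the density at $0$ of the vector of minima of $X$ over the sets $I_i\cap\mathcal K_k$, with weight $\tilde\varphi R$, on the event that $X\ge0$ at the grid points outside the windows.

\smallskip\noindent{\em Step 3: passage to the limit.}
Choose smooth functions $\chi_i$ with disjoint supports in $(-T,T)$ and $\chi_i=1$ on $I_i$. Write $X=X^0+\sum\xi_i\chi_i$, where the vector $\xi_i=\int\chi_i''dX'/\|\chi_i''\|^2$ has a Gaussian density $\rho$ and is independent of $X^0$. Let $m_i$ be the minimum of $X^0$ on $I_i\cap\mathcal K_k$. The density just described, at a point $z\in\IR^{n+1}$, is
\begin{equation}\label{cm}
\IM\big[\rho(z-m)\,\tilde\varphi R;\ X^z\ge0\mbox{ on }\mathcal K_k\setminus\textstyle\bigcup I_i\big],\qquad X^z=X^0+\sum(z_i-m_i)\chi_i,
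\end{equation}
with $\tilde\varphi R$ evaluated at $X^z$. The same formula holds with $[-T,T]$ in place of $\mathcal K_k$.

There are at least two windows, so $\rho(z-m)$ has Gaussian decay in $(\alpha,\beta)$, and dominated convergence applies to \eqref{cm}. The indicator causes no difficulty, because in the continuous case the path $X^z$ with $z=0$ almost never touches zero outside the windows without crossing it. This is clear at $\pm T$ and at the ends of the windows. On a compact subinterval of a gap it follows by making Cameron--Martin shifts which are supported in the gap and constant on the subinterval. Hence at $z=0$ the grid densities converge to the density of the true window minima, and this version of that density is continuous at $0$.

Lemma \ref{palm} and the Markov property give another version. The window $I_i=[a_i,b_i]$, entered in state $(x,v)$ and left in state $(x',v')$, contributes
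$$e_{t_i-a_i}(x-z_i,-v)\ e_{b_i-t_i}(x'-z_i,v')\,dt_i .$$
Each inner gap contributes a bounded killed transition density. Each outer gap, with its factor of $R$, contributes at most a constant times $e^{cv}$, where $c>0$ is fixed and $v$ is the outward velocity. Since $e^{cv}e_t\in L^1$ by Proposition \ref{weights}, continuity of translation in $L^1$ shows that this version is also continuous at $z=0$. So the two agree there.

At $z=0$, the stretch from $t_{i-1}$ to $t_i$ gives $w(l_i)$ times the law of an excursion. The two outer stretches, with their shares of $R\exp(-\frac12\int f^2)$, give $S_{T+t_0}(f_0,1)$ and $S_{T-t_n}(q,0)$. By Step 1 this identifies $E[\varphi;N=n+1]$. Such $\varphi$ determine the law, and letting $T\to\infty$ gives the result.
\endpf

The next lemma compares the wedge polygon with the invelope.

\begin{lemma}\label{est}
Let $u=1$ and $q\le1$. Put $K=1+\sup_t(|B(t)|-|t|/4)$, which has all moments.
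\begin{itemize}
\item[(i)] $|t_0|\le CK$, and $l_1\le CK$ if $f_0\ge1$.
\item[(ii)] If $r=\log\min(c,c^{-1}q^{-2})\ge4$, then $D(t)=c^{-3/2}(H_q-H)(ct)$ satisfies
$E\int_{1/e}^e(D^2+D''^2)\le C(1+r)e^{-\eps r}$.
\item[(iii)] $EV(1,q)=\kappa_0\log(1/q)+O(1)$.
\end{itemize}
\end{lemma}

\proof
Since $H_q'=B$ at the knots, every knot $t$ satisfies
\begin{equation}\label{tang}
\int_{t_0}^tf=B(t)-B(t_0)\le2K+(|t_0|+|t|)/4 .
\end{equation}
If $g(0)\ge1$, let $t$ be the first positive knot. Then $g(s)\ge1-s/t$ on $[0,t]$, so the integral is at least $t_0^2/2+t/2$. If $g(0)<1$, then $\int|s|\mu(ds)=2g(0)<2$. So there is a knot $t\in[-2,2]$, and the integral is at least $t_0^2/2-2$. In both cases $|t_0|\le CK$. For $t=t_1$ the integral is at least $f_0l_1/2$. This proves (i).

As $0\le f\le1+|t_0|$ to the right of $t_0$, it follows that $|H_q(0)|+|H_q'(0)|\le CK^3$. For $t>0$,
$$H_q(t)=H_q(0)+H_q'(0)t+qt^2/2+\int_0^\infty\Gamma(t,s)\mu(ds).$$
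With $\nu$ as in \eqref{obj}, the argument of Proposition \ref{exist} gives
$$\nu[k,k+1]\le5\big(y_k+CK^3-qe^{k/2}/2\big)_+,\qquad k\ge0,$$
while $\nu[k,k+1]\le e^{3(k+1)/2}$ for $k<0$. Now \eqref{apriori} and Lemma \ref{stab} give (ii). The same bounds show that $t<1$ and $t>q^{-2}$ contribute $O(1)$ to $E\|g\|^2$. Hence $E\|g\|^2=2\kappa_0\log(1/q)+O(1)$ by (ii). Finally, $\int Yd\mu=\int H_qd\mu=H_q(0)+\int gf$, so that $V=H_q(0)+\frac12\|g\|^2$.
\endpf

We shall compute $\kappa_0$ from the following identity, which expresses the second derivative of $EV$ through $t_0$ and $\Sigma$ alone.

\begin{lemma}\label{hess}
We have $EV(u,q)=v(u/q^3)$ for a function $v$ with locally absolutely continuous derivative. For almost all $r$,
$$r^2v''(r)=E\big[\,|t_0|^3/3-\Sigma\,t_0^2\,\big],$$
where the polygon on the right has $u=1$ and $q=r^{-1/3}$.
\end{lemma}

\proof
The form of $EV$ follows from Brownian scaling. On a grid, $g/u$ is the projection on a fixed polytope of an affine function of $1/u$. So the maximum of $J$ is $C^1$ in $u$, and the set of knots is piecewise constant. With the knots fixed, $J$ is a quadratic polynomial in $(u,f_1,\dots,f_{n-1})$. Its terms of second order are
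$$u^2|t_0|^3/6-\tfrac12\langle{\bf f},G^+{\bf f}\rangle,\qquad{\bf f}=(-ut_0,f_1,\dots,f_{n-1}).$$
Maximizing over $f_1,\dots,f_{n-1}$, we find that the second derivative in $u$ is $|t_0|^3/3-\Sigma t_0^2$. This is bounded by $CT^3$. It converges in probability as the grid is refined, by Step 1 above, which is valid for every $u$. Take expectations, and let $T\to\infty$ using the bound on the knots. We get $\partial_u^2EV=E[|t_0|^3/3-\Sigma t_0^2]$ in the sense of distributions, and scaling finishes the proof.
\endpf

\section{The distribution of the invelope}

Put $\Psi_\sigma(f)=e^{f^3/6}\psi_\sigma(f,1)$. By \eqref{psi}, $\Psi_\sigma$ is positive and decreasing, and is comparable to $f^{-\sigma/2}$ on $(0,1]$. For $z=(f,u,\sigma)$ let
$$\omega(z)=f^{3/2-2\sigma}/\psi_\sigma(f,u).$$
This depends only on the reduced state $(x,\sigma)$. It is bounded for bounded $x$, and $\omega\ge e^x$ for $x\ge1$. Let $\cE_i=(F_{i-1}^3-F_i^3)/(3U_i)$, the integral of the squared height along the $i$th edge.

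\begin{lemma}\label{erg}
\begin{itemize}
\item[(i)] The reduced chain is aperiodic and positive Harris recurrent, and $\omega$ is integrable under its stationary law.
\item[(ii)] For the stationary chain the sums $T_i$ are finite, $\varrho=E^0\log(F_0/F_1)$ lies in $(0,\infty)$, $E^0\log T_1=2\varrho$, and $E^0\cE_1=1$.
\item[(iii)] From any starting state $z$, as $L\to\infty$,
$$\Delta_L=\frac1L\sum_{n\ge1}\sigma_n\,\omega(Z_n)\,1(e^{-L}<F_n\le1)$$
converges in $L^1$ to the constant $\Delta=E^0[\sigma_0\omega(Z_0)]/\varrho$. For each $a<\infty$, the mean $E_z\Delta_L$ is bounded over $L\ge1$ and $z=(f,1,\sigma)$ with $f\le a$.
\end{itemize}
\end{lemma}

\proof
By Proposition \ref{eigen}, a step can be taken in two stages. First $u'$ is drawn from the distribution function $\psi_\sigma(f,\cdot)/\psi_\sigma(f,u)$. By \eqref{psi}, the variable $\bar x=f^3/(6u')$ is then stochastically smaller than $x$ plus a standard exponential variable. Next, after scaling so that $u'=1$, the pair $(f',\sigma')$ has density proportional to
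\begin{equation}\label{stage}
(f-f')^{-1/2}A_{\sigma\sigma'}(f-f')\,\Psi_{\sigma'}(f'),\qquad0<f'<f .
\end{equation}

(i) The reduced chain has a strictly positive transition density. Take $f=1$, so that $u=1/(6x)$. The exponent in \eqref{kernel} is at most $-l/6$, and therefore
\begin{align*}
\frac{E_z\omega(Z_1)}{\omega(z)}&\le C\int_0^udu'\int_0^{1/u'}\frac{l^{\sigma-1/2}(1+l)e^{-l/6}}{\sqrt{1-u'l}}\,dl\\
&\le C\int_0^u\min(1,u'^{-\sigma-1/2})\,du' .
\end{align*}
The ratio is thus $O(1/x)$. Also $E_z\omega(Z_1)$ is bounded for bounded $x$, since $\omega=O(\sqrt x)$ near $0$ when $\sigma=0$. Hence
\begin{equation}\label{drift}
E_z\omega(Z_1)\le\tfrac12\omega(z)+C .
\end{equation}
From any state with $x\le a$, we have $\bar x\le a+1$ and then $\sigma'=1$ with probability bounded below, by \eqref{stage}. From $(x,1)$ with $x\le a+1$, the transition law dominates a fixed multiple of the one from $(a+1,1)$. So the sublevel sets of $\omega$ are small sets. An irreducible aperiodic chain with this property and \eqref{drift} is positive Harris recurrent, and converges from every state in total variation weighted by $1+\omega$; see \cite[Chapters 15 and 16]{MT}.

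(ii) By (i), $\bar x$ has finite stationary mean. By \eqref{stage} and the behaviour of $\Psi_{\sigma'}$ near $0$, the conditional mean of $\log(f/f')$ is at most $C+\log_+\bar x$. So $0<\varrho<\infty$, and $F_i$ grows exponentially as $i\to-\infty$. Since $\ell_i\le6\bar x_i/F_{i-1}^2$, the sums $T_i$ converge. The sequence $T_iF_i^2$ is stationary, so the ergodic theorem gives $E^0\log T_1=2\varrho$.

For $\theta>0$, the transition density of the chain $(F_i,\theta U_i,\sigma_i)$ is \eqref{kernel} multiplied by
$$\theta^{1/2}e^{-(\theta-1)\cE/2}\,\frac{r(z')}{r(z)},\qquad r(z)=\theta^{-\sigma}\frac{\psi_\sigma(f,u/\theta)}{\psi_\sigma(f,u)} .$$
The product of $n$ successive such factors has mean one, and $r$ depends only on the reduced state. The ergodic theorem and Markov's inequality give $\log\theta\le(\theta-1)E^0\cE_1$. Since this holds for all $\theta>0$, we have $E^0\cE_1=1$.

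(iii) The ergodic theorem gives almost sure convergence. For fixed $b$, the average $L^{-1}\sum_{n\le bL}\omega(Z_n)$ converges almost surely, and its mean converges to the same limit. So it is uniformly integrable. Next, \eqref{stage} is $(f-f')^{-1/2}$ times a decreasing function of $f'$, whence $E_zF_n\le(2/3)^nf$. With $k=\lfloor n/2\rfloor$, the bound \eqref{drift} gives
$$E_z[\omega(Z_n);F_n>e^{-L}]\le2^{-k}E_z\omega(Z_k)+Ce^L(2/3)^kf .$$
For large $b$ the sum of these terms over $n>bL$ is bounded in $L$. This proves uniform integrability. The bound on the means follows as well, since $E_z\omega(Z_n)\le\omega(z)+C$.
\endpf

\paragraph{Proof of Theorem \ref{main}.}
Let $\bar E_L$ refer to the wedge polygon with $u=1$ and with $\log(1/q)$ uniform on $[0,L]$. Multiply \eqref{gibbs} by $\Sigma^\sigma dq/q$, and take as new variables $f_0$, the lengths $l_i$ and the slopes $-u_i$. The Jacobian is $\prod l_i$. By Proposition \ref{weights} and \eqref{det}, the resulting measure is
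$$S(f_0,1)\,\big(A(l_1)\cdots A(l_n)\big)_{\sigma1}\,f_n^{-1/2}\,df_0\prod_{i=1}^n\exp\Big(-\frac{f_{i-1}^3-f_i^3}{6u_i}\Big)\frac{dl_i\,du_i}{\sqrt{2\pi l_i}}$$
on $1>u_1>\dots>u_n>0$, with $f_n=q$. Comparison with \eqref{kernel} shows that this is the law of $n$ steps of the chain started at $(f_0,1,\sigma)$, weighted by $\sigma_n\omega(Z_n)$ and integrated against $c_0\,p(f_0)\Psi_\sigma(f_0)df_0$.

Attach independent excursions to the edges of the chain. Let $\varphi$ be a bounded function of $f_0$ and of the first $j\ge1$ edges and excursions, which vanishes for large $f_0$. Set $\varphi=0$ if $n<j$. Lemma \ref{erg}(iii) gives
\begin{equation}\label{lim}
\lim_{L\to\infty}\bar E_L[\Sigma^\sigma\varphi]=c_0\Delta\int_0^\infty p(f)\Psi_\sigma(f)\,E_{(f,1,\sigma)}\varphi\ df .
\end{equation}
By Lemma \ref{est}(i), $f_0$ is tight. So the case $\sigma=0$ forces $c_0\Delta\int_0^\infty p\Psi_0=1$. Moreover $t_0=q-f_0$, and the values $q>\delta$ contribute $O(1/L)$ to \eqref{lim} for each $\delta>0$. Thus $(f,H_q-Y)$ converges in law, on compact subsets of $(0,\infty)$, to the polygon and excursions generated by the chain. This chain starts at time $-F_0$ from $(F_0,1,0)$, where $F_0$ has density proportional to $p\Psi_0$.

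By Lemma \ref{est}(ii) and the scale invariance of $(Y,H)$, the law of $(H'',H-Y)$ is the limit of the law of this process rescaled by $c$, as $c\to\infty$, in the topology of $L^2_{\rm loc}$. By Lemma \ref{erg}(i), the reduced chain can be coupled in finite time with its stationary version. From then on the two processes differ only by a scaling and a shift of time, and the shift tends to zero under the rescaling. We now average over $\log c$. The rescalings act on the stationary chain as the suspension flow with roof function $\log(T_1/T_0)$. The ergodic theorem for this flow gives \eqref{rep}, with density $(2\varrho)^{-1}\log T_1$, together with the assertion about the excursions. In particular the knots have intensity $dt/(2\varrho t)$, and
$$\kappa_0=EH''(1)^2=\frac{E^0\cE_1}{2\varrho}=\frac1{2\varrho}.$$

It remains to show that $\kappa_0=\kappa$. Apply \eqref{lim} with $\sigma=0$ and with $\sigma=1$. Large values of $f_0$ are negligible, uniformly in $L$, by Lemma \ref{est}(i) and $\Sigma\le l_1/3$. With Proposition \ref{ints} we obtain
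$$\lim_{L\to\infty}\bar E_L\big[3\Sigma t_0^2-|t_0|^3\big]=\frac{\int_0^\infty(3f^2\Psi_1-f^3\Psi_0)\,p\,df}{\int_0^\infty\Psi_0\,p\,df}=\kappa .$$
By Lemma \ref{hess}, with $r=e^{3L}$, the expectation on the left equals
$$-\frac3{\log r}\int_1^rs\,v''(s)\,ds=-\frac{3\big(rv'(r)-v(r)\big)+O(1)}{\log r}.$$
Hence $(v(r)/r)'=-(\kappa/3+o(1))\,r^{-2}\log r$. Lemma \ref{est}(iii) says that $v(r)=\frac13\kappa_0\log r+O(1)$. In particular $v(r)/r\to0$, and integration from $r$ to $\infty$ gives $v(r)=(\kappa/3+o(1))\log r$. So $\kappa_0=\kappa$.
\endpf

\paragraph{Proof of Corollary \ref{unit}.}
The cubic $Q$ is the conditional mean of $Y$ given $(Y(1),B(1))$, so $Y-Q$ is independent of that pair. Its covariance at $x\le x'$ is $x^2(1-x')^2(3x'-x-2xx')/6$. It follows that
$$(Y-Q)(x)=(1-x)^3\,\hat Y\big(x/(1-x)\big)$$
for an integrated Brownian motion $\hat Y$. Let $\hat H$ be its invelope. The fourth derivative of $(1-x)^3\hat H(x/(1-x))$ is $(1-x)^{-5}\hat H''''(x/(1-x))$. By the growth bound and the convexity of $\hat H$, this function vanishes together with its derivative at $0$ and $1$. By uniqueness it equals $H_{[0,1]}-Q$.

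It remains to check that excursions are mapped to excursions by $X\mapsto|\phi'|^{-3/2}X\circ\phi$, whenever $\phi$ is a M\"obius map between compact intervals. For affine $\phi$ this is scaling and reversal. The increasing M\"obius maps of $[0,1]$ onto itself form a group isomorphic to $\IR$, and those which preserve the law of ${\bf e}$ form a closed subgroup. Apply the invariance of $(Y,H)$ under $t\mapsto1/t$ to the excursion over $[t_0,t_1]$ in Theorem \ref{main}. This shows that the subgroup contains the map with $\phi'(0)=t_1/t_0$, for almost every value of that ratio. The ratio has a continuous law, so the subgroup is uncountable, and it is therefore the whole group.
\endpf

\section{Complements}

We now pass from white noise to finite samples.

\paragraph{Proof of Theorem \ref{dim}.}
Identify vectors in $\IR^n$ with step functions on $[0,n]$, and take the increments $B(j)-B(j-1)$ as the normal vector. Let $k_a$ be the component of $(a-t)_+$ orthogonal to the affine functions in $L^2[0,n]$. For $a\in\{\frac32,\frac52,\dots,n-\frac32\}$, let $k_a^\circ$ be the component of the sequence $(a-j+\frac12)_+$ orthogonal to the affine sequences. The cone of convex sequences is the orthogonal sum of the plane of affine sequences and the cone generated by the $k_a^\circ$.

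Let $a\le a'=n-b$. Modulo affine functions, $(a'-t)_+$ may be replaced by $(t-a')_+$, whose support does not overlap that of $(a-t)_+$. Only the affine projections then contribute to the inner products, and we find
\begin{equation}\label{green}
\langle k_a,k_{a'}\rangle=\frac{a^2b^2}{4n^3}\,\Xi,\qquad
\langle k_a^\circ,k_{a'}^\circ\rangle=\frac{(a^2-\frac14)(b^2-\frac14)}{4n(n^2-1)}\,(\Xi+1),
\end{equation}
where $\Xi=2n(n-a-b)+\frac43ab$. On the grid, $\Xi\ge n$.

Put $s=\log(a/(n-a))$, which ranges over an interval $\mathcal J$ of length $2\log n+O(1)$, and divide $k_a$ and $k_a^\circ$ by $(a(n-a)/n)^{3/2}$. Then $y(s)=\int k_a\,dB$ is stationary with covariance $\gamma$. Define $y^\circ(s)$ in the same way from $k^\circ$ at the nearest grid point, and let $\gamma^\circ(s,s')$ be its covariance. Write $\eps_s=e^{|s|}/n$, which is comparable to $1/\min(a,n-a)$ and to the grid spacing at $s$. By \eqref{green}, and because $\log\gamma$ is Lipschitz,
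\begin{equation}\label{cmp1}
\frac{\gamma^\circ(s,s')}{\gamma(s-s')}\ge\frac1C,\qquad
\Big|\frac{\gamma^\circ(s,s')}{\gamma(s-s')}-1\Big|\le C(\eps_s+\eps_{s'}).
\end{equation}
For $a\le n/2$, the function $(a-t)_+$ has norm $O(a^{3/2})$ and is within $O(a^{1/2})$ of its discrete version. The two affine projections differ by $O(1/n)$ in operator norm. So the normalized generators differ by $O(\eps_s)$, and by symmetry this also holds for $a>n/2$. A unit interval near $s$ contains $O(1/\eps_s)$ grid points, and $y$ is $C^1$. Therefore
\begin{equation}\label{cmp2}
E\sup_{[k,k+1]\cap\mathcal J}|y^\circ-y|^2\le C\eps_k .
\end{equation}

Now $\delta_n-2$ is twice the expected maximum of \eqref{obj} over positive measures $\nu$ on $\mathcal J$, with $(y^\circ,\gamma^\circ)$ in place of $(y,\gamma)$. As in Proposition \ref{exist}, positivity of the kernels shows that the masses $\nu[k,k+1]$ of both maximizers have bounded second moments. Evaluate each objective at the maximizer of the other. By \eqref{cmp1} and \eqref{cmp2}, the expected maxima differ by at most $C\sum_k\eps_k^{1/2}=O(1)$, the sum being over the unit intervals which meet $\mathcal J$. Finally, \eqref{growth} and $\kappa_0=\kappa$ give $\delta_n=\kappa|\mathcal J|+O(1)$.
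\endpf

\section{Appendix}

Two computations with the functions $\Psi_\sigma$ were used above. Let $(a)_k$ denote the rising factorial and put
$$a_k=\frac{(2/3)_k(4/3)_k}{k!},\qquad b_k=\frac{(1/3)_k(2/3)_k}{k!},$$
with $a_k=b_k=0$ for $k<0$. Expand the exponentials in \eqref{psi} and insert the beta and gamma moments. The duplication and triplication formulas for the gamma function give the everywhere convergent series
\begin{equation}\label{series}
\Psi_0(f)=\sqrt2\sum_{k\ge0}\frac{a_k\,f^{3k/2}}{(-c_*)^k\,\Gamma(\frac{3k+2}2)},\qquad
\Psi_1(f)=\sum_{k\ge0}\frac{b_k\,f^{(3k-1)/2}}{(-c_*)^k\,\Gamma(\frac{3k+1}2)} .
\end{equation}

\begin{proposition}\label{eigen}
With $f'=f-ul$,
$$\partial_u\psi_\sigma(f,u)=\sum_{\sigma'}\int_0^{f/u}\frac{A_{\sigma\sigma'}(l)}{\sqrt{2\pi l}}\,e^{-(f^3-f'^3)/(6u)}\,\psi_{\sigma'}(f',u)\,dl .$$
Since $\psi_\sigma(f,0+)=0$, the density \eqref{kernel} has total mass one.
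\end{proposition}

\proof
By scaling we may take $u=1$. Let $I^\alpha$ be the Riemann--Liouville integral, which maps $f^s/\Gamma(s+1)$ to $f^{s+\alpha}/\Gamma(s+\alpha+1)$. The two identities become
\begin{align*}
\Big(\frac{f^3}6+\frac12\Big)\Psi_0-\frac f3\Psi_0'&=\frac1{\sqrt2}\Big(\frac16I^{3/2}\Psi_0+I^{1/2}\Psi_1\Big),\\
\Big(\frac{f^3}6-\frac16\Big)\Psi_1-\frac f3\Psi_1'&=\frac1{\sqrt2}\Big(\frac1{16}I^{5/2}\Psi_0+\frac16I^{3/2}\Psi_1\Big).
\end{align*}
By \eqref{series} they are equivalent to
\begin{align*}
(k-1)a_k-k(k-\tfrac23)(k-\tfrac43)\,a_{k-2}&=\tfrac29a_{k-1}-b_k,\\
k\,b_k-(k-\tfrac13)(k-1)(k-\tfrac53)\,b_{k-2}&=\tfrac29b_{k-1}-\tfrac19a_{k-2}
\end{align*}
for $k\ge0$. The case $k=0$ is immediate. For $k\ge1$, express every term as a multiple of $b_{k-1}$ by means of
$$a_k=(3k+1)b_k,\quad kb_k=(k-\tfrac13)(k-\tfrac23)b_{k-1},\quad(k-\tfrac43)a_{k-2}=3(k-1)b_{k-1}.$$
Both relations then reduce to $(k-\frac13)(k-\frac23)=k(k-1)+\frac29$.
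\endpf

\begin{proposition}\label{ints}
With integrals over $(0,\infty)$,
$$\int p\,\Psi_0=c_*\Phi(-1),\qquad\int f^3p\,\Psi_0=3c_*\Phi'(-1),\qquad\int f^2p\,\Psi_1=\tfrac12c_*\Phi(-1).$$
\end{proposition}

\proof
The one-sided moments of the stable density are \cite[Section 2.6]{Zo}
$$\int_0^\infty f^sp(f)\,df=\frac23\,c_*^{2s/3}\,\frac{\Gamma(1+s)}{\Gamma(1+2s/3)},\qquad s\ge0 .$$
Insert a factor $z^k$ in \eqref{series}, with $0<z<1$. This amounts to replacing $\eta_\sigma$ by $z^2\eta_\sigma$. Termwise integration is then justified by absolute convergence, and the three integrals become
$$c_*\sum_k\frac{a_k(-z)^k}{k!},\qquad3c_*\sum_k\frac{a_{k+1}(-z)^k}{k!},\qquad\frac{c_*}2\sum_k\frac{(3k+1)b_k(-z)^k}{k!} .$$
These equal $c_*\Phi(-z)$, $3c_*\Phi'(-z)$ and $\frac12c_*\Phi(-z)$. Let $z\uparrow1$, using \eqref{psi} and dominated convergence.
\endpf

The decimal value in \eqref{kappa} comes from Pfaff's transformation, which gives the rapidly convergent form
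$$\kappa=\frac32-\frac43\cdot\frac{{}_2F_1(\frac53,-\frac13;2;\frac12)}{{}_2F_1(\frac23,-\frac13;1;\frac12)}
=\frac32-\frac43\cdot\frac{0.832755\ldots}{0.867842\ldots}\,.$$

\end{document}
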